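\documentclass[a4paper,10pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\Dqc}{\mathrm{D}_{\mathrm{qc}}}
\newcommand{\DM}{\mathrm{Dmod}}
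\newcommand{\DMc}{\mathrm{Dmod}^c}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sR}{\mathscr{R}}

\begin{document}

\title[Compactifying categories of coherent D-modules]{Compactifying categories of coherent D-modules via metric completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Drinfeld conjectured that the bounded derived category of coherent D-modules on a separated scheme of finite type over a field of characteristic zero has a smooth categorical compactification. We prove this conjecture, and we show that separatedness is not needed. More precisely, the category is a Verdier quotient of the derived category of a smooth projective scheme by a thick subcategory with one generator. It is therefore a metric completion of that derived category. On a smooth projective scheme, we obtain the quotient by turning the order filtration into a Cauchy sequence. In general, we lift functors between completions to the categories being completed, and we glue along the lifts.
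\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth variety \(U\) over a field \(k\) of characteristic zero is an open subset of a smooth proper variety. Consequently, \(\Db(U)\) is a quotient of a smooth and proper dg category by a subcategory with one generator. Such a description of a dg category, up to direct summands, is called \textit{a smooth categorical compactification} \cite[Definition~1.7]{Efimov20A}. It is a strong finiteness property: it implies that the category is homotopically finitely presented, and in particular smooth.

Efimov constructed smooth categorical compactifications of the categories of coherent sheaves and of coherent matrix factorisations on every separated scheme of finite type over \(k\), however singular \cite[Theorem~1.8]{Efimov20A}. In the same paper, he recorded the corresponding problem for D-modules.

\begin{conjecture}[{Drinfeld, see \cite[Conjecture~1.11]{Efimov20A}}]
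\label{C:Drinfeld}
Let \(X\) be a separated scheme of finite type over a field of characteristic zero. Then the dg enhancement of the bounded derived category of coherent D-modules on \(X\) has a smooth categorical compactification.
\end{conjecture}

For smooth \(X\) there is a familiar candidate, namely the noncommutative projective bundle attached to the Rees algebra of differential operators on a compactification of \(X\); see \cite{BenZviNevins08} for curves. The substance of the conjecture is the singular case. There Efimov announced the weaker statement that the category is homotopically finitely presented \cite[Section~1]{Efimov20A}. This does not formally imply the conjecture, because he also found homotopically finitely presented dg categories with no smooth compactification \cite{Efimov20B}. We know of no earlier proof of Conjecture~\ref{C:Drinfeld}.

Our main result proves the conjecture in a stronger form. The scheme may be non-separated, the compactification comes from a projective scheme, and no direct summands have to be added. We write \(\DMc(X)\) for the dg category of bounded complexes of D-modules on \(X\) with coherent cohomology.

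\begin{theorem}[Theorem~\ref{T:Main}]
\label{T:IntroMain}
Let \(X\) be a scheme of finite type over a field of characteristic zero. Then there are a smooth projective scheme \(Y\), an object \(K\in\Db(Y)\), and a dg functor \(\Db(Y)\to\DMc(X)\) which induces an equivalence
\[
\Db(Y)/\langle K\rangle\simeq\DMc(X).
\]
In particular, \(\DMc(X)\) is the completion of \(\Db(Y)\) with respect to the constant metric \(\langle K\rangle\).
\end{theorem}

For smooth projective schemes, we use an argument from Matou\v sek's comparison of Neeman's metric completions \cite{Neeman20} with Verdier quotients \cite{Matousek26}. Matou\v sek realises the objects of a quotient \(\cS/\cK\) as colimits of sequences in \(\cS\). The maps in these sequences have cones in \(\cK\), and the colimits are orthogonal to \(\cK\). He uses this to compute completions. We use it to recognise quotients (Proposition~\ref{P:Recognition}). The sequence we have in mind is the filtration
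\[
\sD_{\leq0}\subseteq\sD_{\leq1}\subseteq\sD_{\leq2}\subseteq\cdots
\]
of differential operators by order. On a smooth projective scheme \(W\) of dimension \(d\), it becomes a Cauchy sequence in a category glued from \(d+1\) copies of \(\Db(W)\). This settles the smooth projective case (Theorem~\ref{T:Smooth}), in a form which also controls families of D-modules.

For an arbitrary scheme, we build the category of D-modules as one builds a CW complex.

\begin{theorem}[Lemma~\ref{L:Correspondence}, Proposition~\ref{P:Cell}]
\label{T:IntroCell}
Let \(X\) be a reduced scheme of finite type. There is a dense open subset \(U\subseteq X\) with a smooth projective compactification \(W\) such that \(\DMc(X)\) is the homotopy pushout of a diagram
\[
\DMc(W)\longleftarrow\DMc(W\setminus U)\longrightarrow\DMc(X\setminus U).
\]
\end{theorem}

By induction, all three terms are completions of smooth and proper categories. The difficulty is that a functor between two such completions has no reason to come from a functor between the categories being completed. For D-modules we show that it always does. The three categories can then be glued along the lifted functors. The pushout is the completion of the glued category with respect to a join of constant metrics (Proposition~\ref{P:Gluing}).

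\begin{theorem}[Corollary~\ref{C:Functors}]
The compactifications in Theorem~\ref{T:IntroMain} can be chosen so that every dg functor \(\DMc(X)\to\DMc(X')\) is induced by a dg functor \(\Db(Y)\to\Db(Y')\).
\end{theorem}

Several ingredients are borrowed. The Koszul argument in Section~\ref{sec:smooth} is a relative form of Beilinson's \cite{Beilinson78}, and the Spencer resolution is classical. Gluing dg categories to resolve singularities is due to Kuznetsov and Lunts \cite{KuznetsovLunts15}. Efimov \cite{Efimov20A} used it, together with a theorem of Orlov \cite{Orlov16}, for coherent sheaves. Comparing lax and strict fibre products by a quotient is familiar from Tamme's work on excision \cite{Tamme18}. The obstruction to lifting an object along a quotient lies in \(K_0\) by Thomason \cite{Thomason97}, and Efimov \cite{Efimov20B,Efimov23} showed that obstructions of this kind govern finiteness properties of dg categories. Condition (P3) in Definition~\ref{D:Presentation} is designed to make them vanish.

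\section{Preliminaries}

\subsection{Notation and conventions}

The field \(k\) has characteristic zero, and all schemes are of finite type over \(k\). Closed subsets carry the reduced structure. Smooth schemes may be disconnected. We write \(\Db(Y)\) for the dg enhancement of the bounded derived category of coherent sheaves on \(Y\).

Small dg categories are \(k\)-linear, pretriangulated and idempotent complete. We work in the \(\infty\)-category of dg categories \cite[Volume~I, Chapter~1]{GaitsgoryRozenblyum17}. Thus functors are quasi-functors, and fibre products are homotopy fibre products. Triangulated terminology refers to homotopy categories. We write \(\RHom\) for morphism complexes and \(\Hom\) for their zeroth cohomology.

For a class \(S\) of objects, \(\langle S\rangle\) is the thick subcategory generated by \(S\), and \(S^\perp\) consists of the objects \(M\) with \(\RHom(S,M)=0\). \textit{The triangulated hull} of \(S\) is its closure under isomorphisms, shifts and cones, without direct summands.

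The derived category of dg modules over a small dg category \(\cA\) is denoted by \(\Ind\cA\). Its compact objects form \(\cA\). A functor \(F\) of small dg categories extends to a coproduct-preserving functor of module categories, again denoted by \(F\). The right adjoint \(F^R\) of this extension also preserves coproducts. Tensor products of small dg categories are completed under cones and summands.

\subsection{Quotient functors}

\begin{definition}
A functor \(q:\cC\to\cA\) of small dg categories is \textit{a quotient functor} if \(\cC/\Ker q\to\cA\) is fully faithful and every object of \(\cA\) is a summand of an object in the image of \(q\).
\end{definition}

\begin{theorem}[{\cite[Theorem~2.1]{Neeman92}}]
\label{T:Neeman}
Let \(\cK\) be a thick subcategory of \(\cC\). Then \(\cK^\perp\subseteq\Ind\cC\) is compactly generated, and the left adjoint of this inclusion restricts to a quotient functor \(\cC\to(\cK^\perp)^c\) with kernel \(\cK\). In particular, for any quotient functor \(q\), the functor \(q^R\) is fully faithful with image \((\Ker q)^\perp\).
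\end{theorem}

\begin{lemma}
\label{L:Quotients}
Let \(q:\cC\to\cA\) be a quotient functor.
\begin{enumerate}[label=(\roman*)]
\item The essential image of \(q\) is a triangulated subcategory.
\item If \(qA\simeq qB\), then there are morphisms \(A\leftarrow C\to B\) whose cones lie in \(\Ker q\).
\item For every small dg category \(\cT\), the functor \(1\otimes q:\cT\otimes\cC\to\cT\otimes\cA\) is a quotient functor with kernel \(\cT\otimes\Ker q\).
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from the full faithfulness of \(\cC/\Ker q\to\cA\) and the calculus of fractions. Part (iii) follows from \cite[Proposition~1.6.3]{Drinfeld04}.
\end{proof}

\subsection{Categories built from varieties}

A small dg category is \textit{proper} if all its morphism complexes have finite dimensional total cohomology. It is \textit{smooth} if its diagonal bimodule is perfect.

\begin{definition}
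A small dg category is \textit{built from varieties} if it is proper and has a finite semiorthogonal decomposition whose components are of the form \(\Db(Y_i)\) with \(Y_i\) smooth and projective.
\end{definition}

The next statement follows from Orlov's gluing theorem by induction on the number of components.

\begin{theorem}[{\cite[Theorem~4.15]{Orlov16}}]
\label{T:Orlov}
A category built from varieties is equivalent to an admissible subcategory of \(\Db(Y)\) for some smooth projective \(Y\). In particular, it is smooth, proper, and generated by one object.
\end{theorem}

If \(\cT\) is smooth and proper, then there is an equivalence
\begin{equation}
\label{E:Kernels}
\Fun(\cT,\cA)\simeq\cT^{\op}\otimes\cA,
\end{equation}
natural in the small dg category \(\cA\) (see \cite[Lemma~2.8]{ToenVaquie07}). For smooth quasi-projective \(Y\) and \(Y'\), we have \(\Db(Y)^{\op}\simeq\Db(Y)\) and \(\Db(Y)\otimes\Db(Y')\simeq\Db(Y\times Y')\) (see \cite[Section~8]{Toen07}).

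\subsection{Metrics and metric completions}

We only need constant metrics. Let \(\cK\) be a thick subcategory of an essentially small triangulated category \(\cS\). A sequence \(E_0\to E_1\to\cdots\) in \(\cS\) is \textit{Cauchy} with respect to \(\cK\) if almost all of its maps have cones in \(\cK\). Its \textit{module colimit} is the cohomological functor \(\varinjlim\Hom(-,E_n)\). The sequence is \textit{compactly supported} if this functor vanishes on \(\cK\). The module colimits of compactly supported Cauchy sequences form a triangulated category \(\mathfrak{S}_{\cK}(\cS)\), \textit{the completion} of \(\cS\) \cite{Neeman20}.

\begin{theorem}[{\cite[Theorem~1.2]{Matousek26}}]
\label{T:Matousek}
There is a fully faithful triangulated functor \(\mathfrak{S}_{\cK}(\cS)\to\cS/\cK\). It is an equivalence if \(\cS\) is Hom-finite over \(k\) and \(\cK\) is countably generated.
\end{theorem}

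\subsection{D-modules}
\label{SS:Dmodules}

We write \(\DM(X)\) for the dg category of all D-modules on a scheme \(X\). We use the following standard facts; see \cite{GaitsgoryRozenblyum14}, \cite[Section~5]{DrinfeldGaitsgory13} and \cite[Volume~II, Chapter~4]{GaitsgoryRozenblyum17}.

\begin{enumerate}[label=(D\arabic*)]
\item The category \(\DM(X)\) depends only on \(X_{\mathrm{red}}\). It is compactly generated, and its compact objects form \(\DMc(X)\). For separated \(X\), the category \(\DMc(X)\) is the enhancement appearing in Conjecture~\ref{C:Drinfeld}.
\item If \(X\) is smooth and separated, then \(\DM(X)\) is the derived category of quasi-coherent right \(\sD_X\)-modules. The functor \(\ind=-\otimes_{\cO_X}\sD_X\) is left adjoint to the forgetful functor. The objects \(\ind\cF\) with \(\cF\in\Db(X)\) are compact generators.
\item A morphism \(f\) gives coproduct-preserving functors \(f^!\) and \(f_*\) satisfying base change. If \(f\) is proper, then \(f_*\) is left adjoint to \(f^!\). If \(f\) is \'etale, then \(f^!\) is left adjoint to \(f_*\).
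\item Let \(i:Z\to X\) be a closed embedding with open complement \(j:U\to X\). Then \(i_*\) and \(j_*\) are fully faithful, and every object \(M\) lies in a triangle
\[
i_*i^!M\to M\to j_*j^!M\to\Sigma i_*i^!M.
\]
The image of \(i_*\) is \(\Ker j^!\), and the image of \(j_*\) is \(\Ker i^!\).
\end{enumerate}

By (D4) and Theorem~\ref{T:Neeman}, the restriction \(j^!:\DMc(X)\to\DMc(U)\) is a quotient functor with kernel \(i_*\DMc(Z)\).

\section{Presenting categories as completions}
\label{sec:presentations}

This section is purely categorical. In Subsection~\ref{SS:Recognition}, we give a criterion for a functor to be a quotient. In Subsection~\ref{SS:Gluing}, we single out a class of compactifications along which functors can be lifted, and we glue them.

\subsection{Quotients via Cauchy sequences}
\label{SS:Recognition}

The proof of the following criterion is the roof argument behind Theorem~\ref{T:Matousek}.

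\begin{proposition}
\label{P:Recognition}
Let \(q:\cS\to\cA\) be a triangulated functor, and let \(\cK\subseteq\Ker q\) be a thick subcategory. Let \(\cG\) be a class of objects of \(\cS\) which generates \(\cS/\cK\) as a thick subcategory. Suppose that for each \(G\in\cG\) there is a sequence \(G=E_0\to E_1\to\cdots\), with all cones in \(\cK\), such that the map
\begin{equation}
\label{E:Comparison}
\varinjlim\Hom(S,E_n)\longrightarrow\varinjlim\Hom(qS,qE_n)\simeq\Hom(qS,qG)
\end{equation}
is bijective for all \(S\in\cS\). Then \(\cS/\cK\to\cA\) is fully faithful.
\end{proposition}

\begin{proof}
Fix \(G\in\cG\), and let \(E\) be the module colimit of the corresponding sequence. By \eqref{E:Comparison}, the functor \(E\) vanishes on \(\cK\), so the sequence is compactly supported. The maps \(G\to E_n\) are invertible in \(\cS/\cK\). Hence \eqref{E:Comparison} factors as
\[
E(S)\xrightarrow{\ \alpha\ }\Hom_{\cS/\cK}(S,G)\xrightarrow{\ \beta\ }\Hom(qS,qG).
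\]

Consider a roof \(S\xleftarrow{s}S'\xrightarrow{f}G\) with \(\cone s\in\cK\). As \(E\) is cohomological and vanishes on \(\cK\), the map \(E(s)\) is bijective. So the class of \(f\) in \(E(S')\) equals \(E(s)(x)\) for some \(x\in E(S)\), and then \(\alpha(x)=fs^{-1}\). Thus \(\alpha\) is surjective. Since \(\beta\alpha\) is bijective, so is \(\beta\).

The objects \(G\) for which \(\beta\) is bijective for every \(S\) form a thick subcategory of \(\cS/\cK\). It contains \(\cG\), so it is the whole category.
\end{proof}

\subsection{Lifting and gluing}
\label{SS:Gluing}

For a smooth projective scheme \(Y\), we abbreviate \(\cA_Y:=\Db(Y)\otimes\cA\) and \(q_Y:=1\otimes q\).

\begin{definition}
\label{D:Presentation}
\textit{A presentation} of a small dg category \(\cA\) is a quotient functor \(q:\cC\to\cA\) such that:
\begin{enumerate}[label=(P\arabic*)]
\item \(\cC\) is built from varieties,
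\item \(\Ker q\) is generated by one object,
\item \(q_Y:\cC_Y\to\cA_Y\) is essentially surjective for every smooth projective \(Y\).
\end{enumerate}
\end{definition}

By Theorem~\ref{T:Orlov}, a presentation is a smooth categorical compactification. Taking \(Y\) to be a point in (P3) and applying Theorem~\ref{T:Matousek}, we get \(\cA\simeq\cC/\Ker q\simeq\mathfrak{S}_{\Ker q}(\cC)\).

\begin{lemma}
\label{L:Lifting}
Let \(q:\cC\to\cA\) be a presentation, and let \(\cT\) be built from varieties. Then every functor \(\cT\to\cA\) is isomorphic to \(qG\) for some functor \(G:\cT\to\cC\).
\end{lemma}

\begin{proof}
By \eqref{E:Kernels}, we have to show that \(1\otimes q:\cT^{\op}\otimes\cC\to\cT^{\op}\otimes\cA\) is essentially surjective. Its essential image is a triangulated subcategory by Lemma~\ref{L:Quotients}. The decomposition of \(\cT\) into components \(\Db(Y_i)\) induces a semiorthogonal decomposition of \(\cT^{\op}\otimes\cA\) with components
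\[
\Db(Y_i)^{\op}\otimes\cA\simeq\cA_{Y_i}.
\]
Each of these lies in the essential image by (P3). Every object is an iterated extension of objects from the components, so the claim follows.
\end{proof}

Recall that the homotopy pushout of small dg categories \(\cA_1\xleftarrow{F_1}\cA_0\xrightarrow{F_2}\cA_2\) is the category of compact objects in the fibre product
\[
\mathbf{M}:=\Ind\cA_1\times_{\Ind\cA_0}\Ind\cA_2
\]
taken along \(F_1^R\) and \(F_2^R\). We only use this description. For \(i=1,2\), let \(\iota_i:\Ind\cA_i\to\mathbf{M}\) be the left adjoint of the projection.

\begin{proposition}
\label{P:Gluing}
In this situation, let \(q_i:\cC_i\to\cA_i\) be presentations for \(i=0,1,2\). Then there is a quotient functor \(q:\cC\to\mathbf{M}^c\) satisfying \textup{(P1)} and \textup{(P2)}. The category \(\cC\) has a semiorthogonal decomposition given by fully faithful functors \(\lambda_i:\cC_i\to\cC\), and \(q\lambda_i\simeq\iota_iq_i\) for \(i=1,2\).
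\end{proposition}

\begin{proof}
By Lemma~\ref{L:Lifting}, for \(i=1,2\) there are functors \(G_i:\cC_0\to\cC_i\) with \(q_iG_i\simeq F_iq_0\). Passing to right adjoints gives
\begin{equation}
\label{E:Adjoints}
G_i^Rq_i^R\simeq q_0^RF_i^R.
\end{equation}
Let \(\mathbf{L}\) be the lax fibre product of \(G_1^R\) and \(G_2^R\). An object \(M\) of \(\mathbf{L}\) consists of objects \(M_i\in\Ind\cC_i\) for \(i=0,1,2\) and morphisms
\[
G_1^RM_1\xrightarrow{u_1}M_0\xleftarrow{u_2}G_2^RM_2.
\]
The three functors \(M\mapsto M_i\) preserve coproducts and jointly detect zero objects. Their left adjoints are
\[
\lambda_0C=(C,0,0),\qquad\lambda_1C=(G_1^RC,C,0),\qquad\lambda_2C=(G_2^RC,0,C).
\]
Hence \(\mathbf{L}\) is compactly generated by the subcategories \(\lambda_i\cC_i\). Put \(\cC:=\mathbf{L}^c\). For \(C\in\cC_j\) and \(C'\in\cC_i\), adjunction gives
\[
\RHom(\lambda_jC,\lambda_iC')\simeq
\begin{cases}
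\RHom(C,C')&\text{if }j=i,\\
\RHom(G_iC,C')&\text{if }j=0\text{ and }i\neq0,\\
0&\text{otherwise.}
\end{cases}
\]
So \(\cC\) is proper and has a semiorthogonal decomposition with components \(\cC_0,\cC_1,\cC_2\). In particular, it is built from varieties.

Choose a generator \(C\) of \(\cC_0\) and generators \(K_i\) of \(\Ker q_i\) for \(i=1,2\). The unit \(C\to G_i^RG_iC\) defines a morphism \(\eta_i:\lambda_0C\to\lambda_iG_iC\). Set
\[
\cK:=\langle\cone\eta_1\oplus\cone\eta_2\oplus\lambda_1K_1\oplus\lambda_2K_2\rangle\subseteq\cC.
\]
We compute \(\cK^\perp\subseteq\mathbf{L}\). The map \(\RHom(\eta_i,M)\) is identified with \(\RHom(C,u_i)\). So \(M\in(\cone\eta_i)^\perp\) if and only if \(u_i\) is invertible. By Theorem~\ref{T:Neeman}, we have \(M\in(\lambda_iK_i)^\perp\) if and only if \(M_i\) lies in the image of the fully faithful functor \(q_i^R\). Therefore
\[
\cK^\perp\simeq\Ind\cA_1\times_{\Ind\cC_0}\Ind\cA_2,
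\]
where the fibre product is taken along the functors \(G_i^Rq_i^R\). By \eqref{E:Adjoints} and the full faithfulness of \(q_0^R\), this fibre product is \(\mathbf{M}\).

Theorem~\ref{T:Neeman} now gives a quotient functor \(q:\cC\to\mathbf{M}^c\) with kernel \(\cK\). For \(i=1,2\), both \(q\lambda_i\) and \(\iota_iq_i\) are left adjoint to the composite \(\mathbf{M}\to\Ind\cA_i\xrightarrow{q_i^R}\Ind\cC_i\), so they are isomorphic.
\end{proof}

\section{D-modules on smooth schemes}
\label{sec:smooth}

In this section, we construct a presentation of \(\DMc(W)\) for \(W\) smooth and projective (Theorem~\ref{T:Smooth}). All statements can be checked on connected components, so we assume that the schemes carrying D-modules have pure dimension \(d\).

\subsection{Families of D-modules}

The following lemma is the source of condition (P3).

\begin{lemma}
\label{L:Spencer}
Let \(U\) be smooth and quasi-projective, and let \(Y\) be smooth and projective. Then \(\DMc(U)_Y\) is the triangulated hull of the objects \(\ind_Y\cF\), where \(\cF\) is a coherent sheaf on \(Y\times U\).
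\end{lemma}

\begin{proof}
Let \(\sE:=\cO_Y\boxtimes\sD_U\) be the sheaf of differential operators on \(Y\times U\) relative to \(Y\), and let \(T\) be the relative tangent bundle. The external product identifies \(\Ind(\DMc(U)_Y)\) with the derived category of quasi-coherent right \(\sE\)-modules. Indeed, it matches the induced compact generators, and it is fully faithful on them by the K\"unneth formula. Under this identification, \(\ind_Y\cF=\cF\otimes\sE\). Compact objects have bounded coherent cohomology. So it suffices to find, for each coherent \(\sE\)-module \(M\), a finite resolution by modules induced from coherent sheaves.

Consider the Spencer complex \(\Sp(M)\). Its term in degree \(-j\) is \((M\otimes\Lambda^jT)\otimes\sE\), for \(0\leq j\leq d\). In local coordinates, it is the Koszul complex of the commuting operators
\[
m\otimes P\longmapsto m\partial_a\otimes P-m\otimes\partial_aP
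\]
on \(M\otimes\sE\). Filtering \(\sE\) by order shows that the action map \(\Sp(M)\to M\) is a quasi-isomorphism.

Choose an \(\cO\)-coherent subsheaf \(M_0\) generating \(M\), and put \(M_n:=M_0\cdot\sE_{\leq n}\). The terms \((M_{n-j}\otimes\Lambda^jT)\otimes\sE\) form a subcomplex \(\Sp_n\), and \(\Sp(M)=\bigcup_n\Sp_n\). The quotient \(\Sp_n/\Sp_{n-1}\) is induced from the degree \(n\) part of the Koszul complex \(\gr M\otimes\Lambda^\bullet T\). The homology of this Koszul complex is coherent over \(\Sym T\) and is annihilated by \(T\). It is therefore concentrated in finitely many degrees. Hence \(\Sp_n/\Sp_{n-1}\) is acyclic for large \(n\), and \(\Sp_n\to M\) is the required resolution.
\end{proof}

\begin{corollary}
\label{C:Extension}
Let \(U\) be open in a smooth projective scheme \(W\), and let \(Y\) be smooth and projective. Then the restriction \(\DMc(W)_Y\to\DMc(U)_Y\) is essentially surjective.
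\end{corollary}

\begin{proof}
Its essential image is a triangulated subcategory by Lemma~\ref{L:Quotients}. It contains the objects from Lemma~\ref{L:Spencer}, because coherent sheaves extend from \(Y\times U\) to \(Y\times W\) and induction commutes with restriction.
\end{proof}

\subsection{The order filtration as a Cauchy sequence}

Fix a smooth projective scheme \(W\) with tangent bundle \(T\), and write \(\sD:=\sD_W\). Let \(\sR:=\bigoplus_{n\geq0}\sD_{\leq n}\hbar^n\) be the Rees algebra. Let \(\mathbf{G}\) be the derived dg category of quasi-coherent graded right \(\sR\)-modules.

For \(n\in\mathbb{Z}\), define \(P_n:\Dqc(W)\to\mathbf{G}\) by
\[
(P_n\cF)_m:=\cF\otimes\sD_{\leq m+n}.
\]
This functor is left adjoint to \(M\mapsto M_{-n}\), and both functors are exact on the abelian categories. Thus
\begin{equation}
\label{E:Homs}
\RHom(P_m\cG,P_n\cF)\simeq\RHom(\cG,\cF\otimes\sD_{\leq n-m}).
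\end{equation}
Multiplication by \(\hbar\) gives a triangle
\[
P_{n-1}\cF\to P_n\cF\to Q_n\cF\to\Sigma P_{n-1}\cF,
\qquad\text{where}\quad(Q_n\cF)_m=\cF\otimes\Sym^{m+n}T.
\]
Setting \(\hbar=1\) is an exact functor on graded modules. It defines \(q:\mathbf{G}\to\DM(W)\), with \(qP_n\cF\simeq\ind\cF\) and \(qQ_n\cF\simeq0\).

We define subcategories \(\cK\subseteq\cC\) of \(\mathbf{G}\) by
\[
\cC:=\langle P_n\cF:\cF\in\Db(W),\ 0\leq n\leq d\rangle,\qquad
\cK:=\langle Q_n\cF:\cF\in\Db(W),\ 1\leq n\leq d\rangle.
\]

\begin{lemma}
\label{L:Window}
The category \(\cC\) is built from varieties, and \(\cK\) is generated by one object.
\end{lemma}

\begin{proof}
By \eqref{E:Homs}, each \(P_n\) is fully faithful, and \(\RHom(P_m\cG,P_n\cF)=0\) for \(m>n\). So \(\cC\) has a semiorthogonal decomposition into \(d+1\) copies of \(\Db(W)\). For \(\cF\in\Db(W)\), the complex \(\cF\otimes\sD_{\leq r}\) has a finite filtration with factors \(\cF\otimes\Sym^jT\), so it lies in \(\Db(W)\). Hence \(\cC\) is proper, again by \eqref{E:Homs}. If \(\cF\) generates \(\Db(W)\), then \(Q_1\cF\oplus\cdots\oplus Q_d\cF\) generates \(\cK\).
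\end{proof}

The objects \(P_n\cF\) with \(n>d\) need not lie in \(\cC\), so we project them. The objects of \(\cC\) are compact in \(\mathbf{G}\). Let \(\rho\) be the right adjoint to the inclusion of the localising subcategory which they generate.

\begin{lemma}
\label{L:Cauchy}
Let \(\cF\in\Db(W)\). Then \(P_0\cF=\rho P_0\cF\to\rho P_1\cF\to\rho P_2\cF\to\cdots\) is a sequence in \(\cC\), and all its maps have cones in \(\cK\).
\end{lemma}

\begin{proof}
It suffices to show that \(\rho Q_n\cF\in\cK\) for all \(n\geq1\) and all \(\cF\in\Db(W)\). We use induction on \(n\). For \(n\leq d\), this holds by the definition of \(\cK\).

Let \(n>d\), and let \(\cF_{(n)}\in\mathbf{G}\) be \(\cF\) placed in internal degree \(-n\). For \(0\leq m\leq d\), we have \(\RHom(P_m\cG,\cF_{(n)})=0\), so \(\rho\cF_{(n)}=0\). Represent \(\cF\) by a bounded complex of vector bundles. The Koszul complex of \(\Sym T=\sR/\hbar\sR\) gives an exact sequence of complexes
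\[
0\to Q_{n-d}(\cF\otimes\Lambda^dT)\to\cdots\to Q_{n-1}(\cF\otimes T)\to Q_n\cF\to\cF_{(n)}\to0.
\]
Thus \(\rho Q_n\cF\) lies in the triangulated hull of the objects \(\rho Q_{n-j}(\cF\otimes\Lambda^jT)\) with \(1\leq j\leq d\). Since \(1\leq n-j<n\), these belong to \(\cK\) by induction.
\end{proof}

\begin{theorem}
\label{T:Smooth}
The functor \(q:\cC\to\DMc(W)\) is a presentation with kernel \(\cK\).
\end{theorem}

\begin{proof}
We apply Proposition~\ref{P:Recognition} to the objects \(P_0\cF\) with \(\cF\in\Db(W)\). They generate \(\cC/\cK\), since \(P_n\cF\simeq P_0\cF\) in the quotient for \(0\leq n\leq d\).

Take the sequence \(E_n:=\rho P_n\cF\) from Lemma~\ref{L:Cauchy}. For \(S\in\cC\), the counit \(E_n\to P_n\cF\) identifies \(\Hom(S,E_n)\) with \(\Hom(S,P_n\cF)\). The counit is natural and is the identity for \(n=0\). So \eqref{E:Comparison} becomes the map
\[
\varinjlim\Hom(S,P_n\cF)\longrightarrow\Hom(qS,\ind\cF)
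\]
induced by \(q\). For \(S=P_m\cG\) with \(\cG\in\Db(W)\), this is the natural map
\[
\varinjlim\Hom(\cG,\cF\otimes\sD_{\leq n-m})\longrightarrow\Hom(\cG,\cF\otimes\sD),
\]
by \eqref{E:Homs} and (D2). It is bijective because \(\cG\) is perfect. Both sides are cohomological in \(S\), so \eqref{E:Comparison} is bijective for all \(S\in\cC\).

Hence \(\cC/\cK\to\DMc(W)\) is fully faithful. Its image contains the generators \(\ind\cF\), so \(q\) is a quotient functor with kernel \(\cK\). Conditions (P1) and (P2) hold by Lemma~\ref{L:Window}.

Finally, let \(Y\) be smooth and projective. The essential image of \(q_Y\) is a triangulated subcategory by Lemma~\ref{L:Quotients}. Since \(qP_0\simeq\ind\), it contains \(\ind_Y\cF\) for every \(\cF\in\Db(Y\times W)\). So (P3) follows from Lemma~\ref{L:Spencer}.
\end{proof}

\section{D-modules on arbitrary schemes}
\label{sec:general}

In Subsection~\ref{SS:Cells}, we express the category of D-modules on a scheme as a pushout of simpler ones. The main theorem is proved in Subsection~\ref{SS:Main}.

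\subsection{Attaching a cell}
\label{SS:Cells}

Throughout this subsection, \(X\) is a non-empty reduced scheme, not necessarily separated. A morphism of reduced schemes is \textit{birational} if it induces a bijection on generic points and isomorphisms on their residue fields. Such a morphism is an isomorphism over a dense open subset of its target.

\begin{lemma}
\label{L:Correspondence}
There is a diagram \(X\xleftarrow{\pi}V\xrightarrow{p}W\) such that:
\begin{enumerate}[label=(\roman*)]
\item \(W\) is smooth and projective, \(\pi\) is proper, and \(p\) is \'etale,
\item there is a dense open subset \(U\subseteq V\) which both \(\pi\) and \(p\) map isomorphically onto dense open subsets, and \(\pi^{-1}\pi(U)=U=p^{-1}p(U)\).
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a dense affine open subset \(U_0\subseteq X\), and embed it as a dense open subset of a reduced projective scheme \(W_0\). Let \(V_0\) be the closure of \(U_0\) in \(X\times W_0\). Both projections from \(V_0\) are birational, and \(V_0\to X\) is proper.

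By the flattening theorem \cite[Premi\`ere partie, Th\'eor\`eme~5.2.2]{RaynaudGruson71}, there is a blow-up \(W_1\to W_0\) with nowhere dense centre such that the strict transform \(V_1\) of \(V_0\) is flat over \(W_1\). Let \(W\to W_1\) be a projective resolution of singularities \cite{Hironaka64}, and put \(V:=V_1\times_{W_1}W\).

The projection \(p:V\to W\) is flat, and it is an isomorphism over a dense open subset. Hence \(V\) is reduced, and \(p\) is birational and quasi-finite. As \(W\) is normal, Zariski's main theorem shows that \(p\) restricts to an open embedding on every affine open subset of \(V\). In particular, \(p\) is \'etale. The composite \(\pi:V\to V_1\to V_0\to X\) is proper and birational.

Choose dense open subsets of \(X\) and \(W\) over which \(\pi\) and \(p\), respectively, are isomorphisms. The intersection \(U\) of their preimages satisfies (ii).
\end{proof}

We fix such a diagram and regard \(U\) as an open subset of both \(X\) and \(W\). Put \(Z:=X\setminus U\) and \(D:=W\setminus U\). Both have smaller dimension than \(X\). We denote the inclusions by
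\[
Z\xrightarrow{i}X\xleftarrow{j}U
\qquad\text{and}\qquad
D\xrightarrow{i'}W\xleftarrow{j'}U.
\]
Call a D-module on \(X\) \textit{torsion} if it lies in \(\Ker j^!\), and \textit{local} if it lies in \(\Ker i^!\). Use the same words on \(W\), with \(j'\) and \(i'\). On either scheme, write \(\Gamma M\to M\to LM\) for the triangle from (D4). We identify \(\DM(Z)\) and \(\DM(D)\) with the categories of torsion objects.

Define
\[
F:=\pi_*p^!:\DM(W)\to\DM(X).
\]
By (D3), its right adjoint is \(F^R=p_*\pi^!\). This preserves coproducts, so \(F\) preserves compact objects.

\begin{lemma}
\label{L:Supports}
We have \(j^!F\simeq j'^!\). Both \(F\) and \(F^R\) preserve torsion objects and local objects, and they are mutually inverse equivalences on the local objects.
\end{lemma}

\begin{proof}
Base change and Lemma~\ref{L:Correspondence}(ii) give \(j^!F\simeq j'^!\) and \(j'^!F^R\simeq j^!\). So both functors preserve torsion objects.

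Let \(E:=V\setminus U\). As a set, \(E=\pi^{-1}(Z)=p^{-1}(D)\). Write \(\pi_E:E\to Z\) and \(p_E:E\to D\) for the induced maps. Base change and (D1) give \(i^!F\simeq\pi_{E*}p_E^!i'^!\), so \(F\) preserves local objects. The local objects are the right orthogonal of the torsion objects. Hence \(F^R\) preserves local objects by adjunction.

The functors \(j^!\) and \(j'^!\) identify both categories of local objects with \(\DM(U)\). So \(F\) restricts to an equivalence between them, and its right adjoint is the inverse.
\end{proof}

In particular, \(F\) and \(F^R\) commute with \(\Gamma\) and \(L\). Moreover, \(F\) restricts to a functor \(F_D:\DMc(D)\to\DMc(Z)\), and \(F_D^R\) is the restriction of \(F^R\).

\begin{proposition}
\label{P:Cell}
Let \(\mathbf{M}\) be the fibre product associated with the diagram
\[
\DMc(W)\xleftarrow{i'_*}\DMc(D)\xrightarrow{F_D}\DMc(Z).
\]
Then the functor \(R:\DM(X)\to\mathbf{M}\), \(M\mapsto(F^RM,\Gamma M)\), is an equivalence. Under this equivalence, \(\iota_1\simeq F\) and \(\iota_2\simeq i_*\).
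\end{proposition}

\begin{proof}
An object of \(\mathbf{M}\) consists of \(A\in\DM(W)\), a torsion object \(B\in\DM(X)\), and an isomorphism \(\Gamma A\simeq F^RB\). The isomorphism is adjoint to a morphism \(F\Gamma A\to B\). For \(M\in\DM(X)\), we have
\[
\RHom\big((A,B),RM\big)\simeq\RHom(FA,M)\times_{\RHom(F\Gamma A,M)}\RHom(B,M).
\]
So \(R\) has a left adjoint \(\Phi\), which sends \((A,B)\) to the homotopy pushout of \(FA\leftarrow F\Gamma A\to B\). There is a natural triangle
\[
B\to\Phi(A,B)\to FLA\to\Sigma B.
\]
Its first term is torsion, and its third term is local by Lemma~\ref{L:Supports}. Thus \(\Gamma\Phi(A,B)\simeq B\) and \(L\Phi(A,B)\simeq FLA\).

Consider the counit \(\Phi RM\to M\). After applying \(\Gamma\), it is the identity of \(\Gamma M\). After applying \(L\), it is the counit \(FF^RLM\to LM\), which is invertible by Lemma~\ref{L:Supports}. Hence \(R\) is fully faithful.

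Suppose that \(\Phi(A,B)=0\). Then \(B=0\) and \(FLA=0\). The first equality gives \(\Gamma A\simeq F^RB=0\), and the second gives \(LA=0\). So \((A,B)=0\), and \(\Phi\) is conservative. A fully faithful functor with a conservative left adjoint is an equivalence.

The two projections from \(\mathbf{M}\) correspond to \(F^R\) and \(i^!\), whose left adjoints are \(F\) and \(i_*\).
\end{proof}

\subsection{Construction of the compactification}
\label{SS:Main}

\begin{theorem}
\label{T:Presentation}
For every scheme \(X\), the category \(\DMc(X)\) has a presentation.
\end{theorem}

\begin{proof}
We use induction on \(\dim X\), starting with the empty scheme. By (D1), we may assume that \(X\) is reduced. Keep the notation of Subsection~\ref{SS:Cells}.

The categories \(\DMc(D)\) and \(\DMc(Z)\) have presentations \(q_0\) and \(q_2\) by induction. The category \(\DMc(W)\) has a presentation \(q_1\) by Theorem~\ref{T:Smooth}. Proposition~\ref{P:Gluing} and Proposition~\ref{P:Cell} give a quotient functor \(q:\cC\to\DMc(X)\) satisfying (P1) and (P2), with
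\[
q\lambda_1\simeq Fq_1\qquad\text{and}\qquad q\lambda_2\simeq i_*q_2.
\]

It remains to check (P3). Let \(Y\) be smooth and projective, and let \(\cI\subseteq\DMc(X)_Y\) be the essential image of \(q_Y\). It is a triangulated subcategory by Lemma~\ref{L:Quotients}. As \(q_1\) and \(q_2\) satisfy (P3), it contains the image of \(F_Y\) and the subcategory \(\DMc(Z)_Y\). By Lemma~\ref{L:Quotients}(iii), the latter is the kernel of the quotient functor
\[
j^!_Y:\DMc(X)_Y\to\DMc(U)_Y.
\]

Let \(M\in\DMc(X)_Y\). By Corollary~\ref{C:Extension}, there is \(N\in\DMc(W)_Y\) whose restriction to \(U\) is \(j^!_YM\). By Lemma~\ref{L:Supports}, we get \(j^!_YF_YN\simeq j^!_YM\). Lemma~\ref{L:Quotients}(ii) provides morphisms
\[
F_YN\longleftarrow M'\longrightarrow M
\]
with cones in \(\DMc(Z)_Y\subseteq\cI\). Since \(F_YN\in\cI\), we conclude that \(M'\in\cI\), and then that \(M\in\cI\).
\end{proof}

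\begin{theorem}
\label{T:Main}
For every scheme \(X\), there are a smooth projective scheme \(Y\), an object \(K\in\Db(Y)\), and a dg functor \(\Db(Y)\to\DMc(X)\) which gives equivalences
\[
\mathfrak{S}_{\langle K\rangle}\big(\Db(Y)\big)\simeq\Db(Y)/\langle K\rangle\simeq\DMc(X).
\]
In particular, Conjecture~\ref{C:Drinfeld} holds.
\end{theorem}

\begin{proof}
Let \(q:\cC\to\DMc(X)\) be a presentation. By Theorem~\ref{T:Orlov}, we may regard \(\cC\) as an admissible subcategory of some \(\Db(Y)\). The right adjoint \(r:\Db(Y)\to\cC\) of the inclusion is a Verdier quotient. Its kernel is generated by the projection \(K'\) of a generator of \(\Db(Y)\) to \(\cC^\perp\).

Let \(K''\in\cC\) generate \(\Ker q\), and put \(K:=K'\oplus K''\). Every object of \(\Db(Y)\) is an extension of an object of \(\cC^\perp\) by its image under \(r\). Hence \(\Ker(qr)=\langle K\rangle\). Both \(r\) and \(q\) are essentially surjective quotient functors, so \(qr\) induces the second equivalence. The first one is Theorem~\ref{T:Matousek}.
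\end{proof}

Since a smooth categorical compactification implies homotopy finiteness \cite[Section~2]{Efimov20A}, we also recover the result announced by Efimov and extend it to non-separated schemes.

\begin{corollary}
For every scheme \(X\), the dg category \(\DMc(X)\) is homotopically finitely presented. \qed
\end{corollary}

\begin{corollary}
\label{C:Functors}
Let \(qr:\Db(Y)\to\DMc(X)\) and \(q'r':\Db(Y')\to\DMc(X')\) be as in the proof of Theorem~\ref{T:Main}. For every dg functor \(H:\DMc(X)\to\DMc(X')\), there is a dg functor \(G:\Db(Y)\to\Db(Y')\) with \(q'r'G\simeq Hqr\).
\end{corollary}

\begin{proof}
Apply Lemma~\ref{L:Lifting} to the functor \(Hqr\) and the presentation \(q':\cC'\to\DMc(X')\). Then compose the lift with the inclusion \(\cC'\subseteq\Db(Y')\).
\end{proof}

We finish with three curves for which the presentation can be read off from the proof.

\begin{example}
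For \(X=\mathbb{P}^1\), the category \(\cC\) in Theorem~\ref{T:Smooth} has the full exceptional collection
\[
P_0\cO,\quad P_0\cO(1),\quad P_1\cO,\quad P_1\cO(1).
\]
The coherent D-modules on \(\mathbb{P}^1\) are obtained by inverting the two morphisms \(\hbar:P_0\cO\to P_1\cO\) and \(\hbar:P_0\cO(1)\to P_1\cO(1)\).
\end{example}

\begin{example}
Let \(X\) be the nodal cubic obtained by identifying \(0\) and \(\infty\) in \(\mathbb{P}^1\). Take \(V=W=\mathbb{P}^1\) and \(U=\mathbb{G}_m\). Then \(D=\{0,\infty\}\), and \(Z\) is the node. The functor \(F_D\) sends both delta modules to the delta module at the node. So \(\DMc(X)\) is a completion of a smooth and proper category with a full exceptional collection of length \(2+4+1=7\).
\end{example}

\begin{example}
Let \(X\) be the affine line with a doubled origin. Take \(V=X\), \(W=\mathbb{P}^1\) and \(U=\mathbb{G}_m\). Again \(D=\{0,\infty\}\), while \(Z\) consists of the two origins. Now \(F_D\) kills the delta module at \(\infty\), and it sends the one at \(0\) to the sum of the delta modules at the two origins. The resulting compactification has a full exceptional collection of length \(2+4+2=8\).
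\end{example}

\begin{thebibliography}{99}

\bibitem{Beilinson78} A.~Beilinson, \textit{Coherent sheaves on \(\mathbb{P}^n\) and problems of linear algebra}, Funct. Anal. Appl. \textbf{12} (1978), 214--216.

\bibitem{BenZviNevins08} D.~Ben-Zvi and T.~Nevins, \textit{Perverse bundles and Calogero--Moser spaces}, Compos. Math. \textbf{144} (2008), 1403--1428.

\bibitem{Drinfeld04} V.~Drinfeld, \textit{DG quotients of DG categories}, J. Algebra \textbf{272} (2004), 643--691.

\bibitem{DrinfeldGaitsgory13} V.~Drinfeld and D.~Gaitsgory, \textit{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. \textbf{23} (2013), 149--294.

\bibitem{Efimov20A} A.~I.~Efimov, \textit{Homotopy finiteness of some DG categories from algebraic geometry}, J. Eur. Math. Soc. \textbf{22} (2020), 2879--2942; arXiv:1308.0135.

\bibitem{Efimov20B} A.~I.~Efimov, \textit{Categorical smooth compactifications and generalized Hodge-to-de Rham degeneration}, Invent. Math. \textbf{222} (2020), 667--694.

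\bibitem{Efimov23} A.~I.~Efimov, \textit{Wall finiteness obstruction for DG categories}, preprint, 2023.

\bibitem{GaitsgoryRozenblyum14} D.~Gaitsgory and N.~Rozenblyum, \textit{Crystals and D-modules}, Pure Appl. Math. Q. \textbf{10} (2014), 57--154.

\bibitem{GaitsgoryRozenblyum17} D.~Gaitsgory and N.~Rozenblyum, \textit{A study in derived algebraic geometry}, Volumes I and II, Mathematical Surveys and Monographs 221, American Mathematical Society, 2017.

\bibitem{Hironaka64} H.~Hironaka, \textit{Resolution of singularities of an algebraic variety over a field of characteristic zero I, II}, Ann. of Math. \textbf{79} (1964), 109--203 and 205--326.

\bibitem{KuznetsovLunts15} A.~Kuznetsov and V.~A.~Lunts, \textit{Categorical resolutions of irrational singularities}, Int. Math. Res. Not. (2015), no.~13, 4536--4625.

\bibitem{Matousek26} C.~Matou\v sek, \textit{Comparing metric completions of triangulated categories with Verdier quotients}, arXiv preprint, October 2026.

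\bibitem{Neeman92} A.~Neeman, \textit{The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. \textbf{25} (1992), 547--566.

\bibitem{Neeman20} A.~Neeman, \textit{Metrics on triangulated categories}, J. Pure Appl. Algebra \textbf{224} (2020), 106206.

\bibitem{Orlov16} D.~Orlov, \textit{Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. \textbf{302} (2016), 59--105.

\bibitem{RaynaudGruson71} M.~Raynaud and L.~Gruson, \textit{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem{Tamme18} G.~Tamme, \textit{Excision in algebraic K-theory revisited}, Compos. Math. \textbf{154} (2018), 1801--1814.

\bibitem{Thomason97} R.~W.~Thomason, \textit{The classification of triangulated subcategories}, Compos. Math. \textbf{105} (1997), 1--27.

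\bibitem{Toen07} B.~To\"en, \textit{The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. \textbf{167} (2007), 615--667.

\bibitem{ToenVaquie07} B.~To\"en and M.~Vaqui\'e, \textit{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007), 387--444.

\end{thebibliography}

\end{document}
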